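\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Spin}{\mathrm{Spin}}

\begin{document}
\title[]{2-knot conormal and Gluck twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Shende proved that the Legendrian conormal of a knot in $\R^3$ determines the knot up to mirror image.
We show that the conormal of a 2-knot in $\R^4$ determines the 2-knot up to diffeomorphism after connected sums with $S^2\times S^2$, and that it is a complete invariant of fibered 2-knots with torsion-free group.
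These results hold for the projectivized conormal with no further assumption, and for the unit conormal when the integral group ring has only trivial units.
We also show that the unit conormal distinguishes every non-trivial odd twist-spun knot from its Gluck reconstruction, which has the same exterior.
\end{abstract}

\section{Introduction}

The unit conormal bundle of a knot in $\R^3$ is a Legendrian torus, whose contact homology is the knot contact homology \cite{ng-frame}, \cite{kch}, \cite{celn}.
Shende \cite{shende} proved that this torus determines the knot up to mirror image, and Ekholm, Ng, Shende \cite{ens} gave a second proof by holomorphic curves.
Both proofs recover the knot group with its peripheral subgroup, and then apply Waldhausen's theorem.

Much less is known in $\R^4$.
The cord ring of Ng and Gadgil \cite{ng2} tells many spun knots from the unknot, and Matsuda \cite{matsuda} proposed differential graded algebras built from diagrams of surfaces.
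Shende's argument recovers the integral group ring of the knot group in every dimension.
See \cite{asplund}, \cite{okamoto} for examples in higher dimensions.
However, a 2-knot is not determined by its group, nor even by its exterior \cite{cappell-shaneson}, \cite{gordon}.
We ask how much of the 2-knot itself the conormal remembers.

A {\it 2-knot} $K$ is a smoothly embedded, unoriented 2-sphere in $\R^4\subset S^4$.
Its {\it group} is $\pi_1(S^4\setminus K)$.
Its {\it conormal} $\Lambda_K\subset S^*\R^4$ is the Legendrian submanifold of unit covectors along $K$ that vanish on $TK$.
We call a Legendrian isotopy {\it symmetric} if each of its members is invariant under $\xi\mapsto-\xi$.
A symmetric isotopy of conormals is the same as a Legendrian isotopy of their images in the projectivized cotangent bundle.
Two 2-knots $K_0,K_1$ are {\it stably equivalent} if, for some $r\geq 0$, there is an orientation-preserving diffeomorphism
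$$(S^4\,\#\,r(S^2\times S^2),\,K_0)\cong(S^4\,\#\,r(S^2\times S^2),\,K_1),$$
where the sums are taken away from the knots.

\begin{theorem}\label{main-theorem}
Let $K_0,K_1$ be 2-knots with groups $G_0,G_1$, and let $\Lambda_{K_0}$ be Legendrian isotopic to $\Lambda_{K_1}$.
Suppose that one of the following holds. \\
$(1)$ Every unit of $\Z[G_0]$ lies in $\pm G_0$. \\
$(2)$ The Legendrian isotopy is symmetric. \\
Then $K_0$ and $K_1$ are stably equivalent.
\end{theorem}

Condition (1) holds for left-orderable groups, and it is the property of classical knot groups used in \cite{shende}, \cite{ens}.
Condition (2) places no restriction on the knots.
For fibered 2-knots with torsion-free group, no stabilization is needed.

\begin{theorem}\label{fibered}
In the situation of Theorem \ref{main-theorem}, suppose that $K_0$ and $K_1$ are fibered, and that $G_0$ is torsion-free.
Then $K_0$ is smoothly isotopic to $K_1$.
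\end{theorem}

There is no mirror ambiguity in these statements.
The next theorem shows that the conormal sees more than the exterior, and it needs neither (1) nor (2).
The Gluck reconstruction $K^*$ of a twist-spun knot $K$ is again a 2-knot in the standard $S^4$ \cite{gordon}, and its exterior is diffeomorphic to that of $K$.

\begin{theorem}\label{gluck}
Let $K$ be the $n$-twist spin of a non-trivial knot in $\R^3$, where $n\geq3$ is odd.
Then $\Lambda_K$ is not Legendrian isotopic to $\Lambda_{K^*}$.
\end{theorem}

That $K$ and $K^*$ are different 2-knots is due to Gordon \cite{gordon} and Plotnick \cite{plotnick}.

In $\S$3, following Shende, we obtain from a Legendrian isotopy an equivalence between the algebras of chains on the loop spaces of the exteriors.
Such an equivalence need not come from a map of spaces.
In $\S$4 we show that it respects the knot groups under (1) or (2); the case (2) is a positivity argument with Verdier duality.
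The main step is in $\S$5, where we show that it then preserves a spin bordism class.
Integer coefficients suffice for this, because the Hopf map appears in the homology of a loop space as the square of a class of degree 1.
Theorems \ref{main-theorem}, \ref{fibered} and \ref{gluck} are proved in $\S$6, $\S$7 and $\S$8.

We do not know whether Theorem \ref{main-theorem} holds without (1) and (2), and we do not decide whether the conormal is a complete invariant of all 2-knots.

\section{Definition}

Let $K$ be a 2-knot, let $N_K$ be its closed $\varepsilon$-neighborhood, and let $X_K$ be the closure of $S^4\setminus N_K$.
We write $\iota\colon\partial X_K\to X_K$ for the inclusion, and $p\colon\partial X_K\to K$ for the trivial circle bundle whose fibers are the meridians.
We identify $\Lambda_K$ with $\partial X_K$ by $(y,\xi)\mapsto y-\varepsilon\xi$.

Let $R_t$ be the rotation of $S^2$ through the angle $t\in S^1=\R/2\pi\Z$ about the poles.
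The {\it Gluck twist} is the diffeomorphism $\tau(y,z)=(R_zy,z)$ of $S^2\times S^1$.
The mapping class group of $S^2\times S^1$ is $(\Z/2)^3$, generated by $\tau$ and reflections of the two factors \cite{gluck}.
The {\it Gluck reconstruction} $K^*$ is the core of $N_K$ after $N_K$ is reglued to $X_K$ by $\tau$.

Let $X$ be a connected CW complex with fundamental group $G$.
We write $\Loc(X)$ for the $\infty$-category of local systems of complexes of abelian groups on $X$.
It is the category of modules over the differential graded algebra $A(X)=C_*(\Omega X)$.
Pull-back $f^*$ along a map $f$ has a left adjoint $f_\sharp$.
For a point $x\in X$, the object $E_x=x_\sharp\Z$ is the free $A(X)$-module of rank one, and it corepresents the stalk at $x$.
Let
$$Y(X)=BGL_1(A(X))$$
be the space of objects of $\Loc(X)$ isomorphic to $E_x$, and define $h\colon X\to Y(X)$ by $h(x)=E_x$.
The functors $f_\sharp$ make $Y$ a functor on spaces, and $h$ is natural.
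On fundamental groups, $h$ is the inclusion $G\subset\Z[G]^\times$.

We regard $X$ as a subcomplex of $BG$, and we put
$$Q(X)=\Omega_4^{\Spin}(BG,X).$$
Let $W$ be a compact connected spin 4-manifold with non-empty connected boundary.
A map $b\colon\partial W\to X$ and a homomorphism $\rho\colon\pi_1(W)\to G$ compatible with $b$ determine a map $(W,\partial W)\to(BG,X)$ up to homotopy.
We denote its class by $[W,b,\rho]\in Q(X)$.
Let $\sigma\colon\pi_3(X)=\pi_4(BG,X)\to Q(X)$ be the Hurewicz map, which is $G$-invariant.
If $W$ is triangulated, and $b$ extends to a map $f$ from the 3-skeleton to $X$ that induces $\rho$, then
\begin{equation}\label{sum}
[W,b,\rho]=\sum_\Delta\sigma(f|_{\partial\Delta}),
\end{equation}
where $\Delta$ runs over the 4-simplices, oriented as $W$.

The pair $(BG,X)$ is 2-connected, so that $H_3(BG,X;\Z/2)=(\pi_2(X)\otimes\Z/2)_G$.
The Atiyah--Hirzebruch spectral sequence gives an exact sequence
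\begin{equation}\label{ahss}
H_5(BG,X;\Z)\to H_3(BG,X;\Z/2)\to Q(X)\to H_4(BG,X;\Z)\to0.
\end{equation}
The first map is reduction mod 2 followed by the dual of $Sq^2$; see \cite{teichner}.
The second map sends the class of $v\in\pi_2(X)$ to $\sigma(v\circ\eta)$, where $\eta\colon S^3\to S^2$ is the Hopf map.

For example, $Q(S^2)=\Omega_3^{\Spin}(S^2)=\Z/2$ is generated by $\sigma(\eta)$.
Define $b_R\colon S^2\times S^1\to S^2$ by $b_R(y,t)=R_ty$.
The preimage of a pole is a circle whose framing differs from the bounding one by a full turn.
Hence
\begin{equation}\label{rotation}
[S^2\times D^2,b_R,1]=\sigma(\eta)\neq0\quad\mbox{in }Q(S^2).
\end{equation}

\section{Legendrian isotopy}

In $\S\S$3, 4, 6 and 7, we fix a Legendrian isotopy from $\Lambda_{K_0}$ to $\Lambda_{K_1}$, and we write $X_i$ for $X_{K_i}$.
We extend the isotopy to a contact isotopy $\varphi_t$ of $S^*S^4$ that is the identity over a neighborhood of $\infty$.
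In the symmetric case we average the contact vector field, so that $\varphi_t$ commutes with $\xi\mapsto-\xi$.
We write $\varphi$ for $\varphi_1$, and also for its restriction $\partial X_0\to\partial X_1$.

The following proposition is the derived form of the argument in \cite{shende}.

\begin{proposition}\label{equivalence}
There are equivalences $T_X\colon\Loc(X_0)\to\Loc(X_1)$ and $T_K\colon\Loc(K_0)\to\Loc(K_1)$ with natural isomorphisms
$$\iota^*T_X\cong\varphi_*\iota^*,\qquad p^*T_K\cong\varphi_*p^*.$$
The functor $T_X$ preserves the stalk at $\infty$ and the constant local system $\Z$.
The two functors induce homotopy equivalences $\Psi_X\colon Y(X_0)\to Y(X_1)$ and $\Psi_K\colon Y(K_0)\to Y(K_1)$ such that
$$\Psi_X\circ h\circ\iota\simeq h\circ\iota\circ\varphi,\qquad\Psi_K\circ h\circ p\simeq h\circ p\circ\varphi.$$
\end{proposition}

\begin{proof}
Let $\Sh$ be the stable $\infty$-category of sheaves of complexes of abelian groups on $S^4$, and let $\MS(\cF)\subset S^*S^4$ be the microsupport of $\cF$.
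We use the following three facts.
See \cite[\S6]{nadler-shende}, \cite{kuo-li} for their $\infty$-categorical form.

(a) There is a unique sheaf on $S^4\times S^4\times[0,1]$ that restricts at $t=0$ to the constant sheaf on the diagonal, and whose microsupport lies in the Legendrian trace of the graphs of $\varphi_t$.
Convolution with its restriction to $t=1$ is an equivalence $T\colon\Sh\to\Sh$ with $\MS(T\cF)=\varphi(\MS(\cF))$.
The inverse of $T$ is obtained in the same way from $\varphi_t^{-1}$ \cite[Proposition 3.2, Theorem 3.7]{gks}.
The kernel is constant in $t$ over a neighborhood of $\infty$, so $T$ commutes with restriction to that neighborhood.

(b) The quotients $\Sh/\{\cF\mid\MS(\cF)\cap O=\emptyset\}$, for open sets $O\subset S^*S^4$, form a presheaf of categories.
In its sheafification, the sheaf of morphisms is $\mu hom$ \cite[Theorem 6.1.2]{ks}.
Therefore $\mu hom(T\cE,T\cF)\cong\varphi_*\mu hom(\cE,\cF)$ naturally.
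Moreover, $T$ takes simple sheaves to simple sheaves \cite[\S7.5]{ks}.

(c) We have $\MS(\cF)\subset\Lambda_K$ if and only if $\cF$ is locally constant on $K$ and on $S^4\setminus K$.
For such $\cF$, the sheaf $m(\cF)=\mu hom(\Z_K,\cF)|_{\Lambda_K}$ is the microlocalization along $K$ \cite[Proposition 4.4.3]{ks}.
By the definition of the Fourier--Sato transform, it is the fiber of the natural map $p^*(\cF|_K)\to\cF|_{\partial X_K}$.

Let $i$ and $j$ be the inclusions of $K$ and $S^4\setminus K$.
Among the sheaves with microsupport in $\Lambda_K$, those with zero stalk at $\infty$ form the subcategory $i_*\Loc(K)$.
Its left orthogonal is $j_!\Loc(X_K)$.
By (a), $T$ restricts to equivalences $T_K$ and $T_X$ between these subcategories.
It then preserves the triangle $j_!j^*\cF\to\cF\to i_*i^*\cF$, so that $j^*T\cong T_Xj^*$.

The sheaf $T\Z_{S^4}$ has empty microsupport and stalk $\Z$, so it is $\Z_{S^4}$.
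Thus $T_X\Z\cong\Z$.
The sheaf $T\Z_{K_0}$ is simple and lies in $i_*\Loc(K_1)$, so it is a shift of $\Z_{K_1}$.
The shift is zero, since $T$ preserves $\Hom(\Z_{S^4},\,\cdot\,)$.
Now (b) gives $mT\cong\varphi_*m$.
By (c), $m(i_*L)\cong p^*L$ and $m(j_!L)\cong\iota^*L[-1]$.
This gives the two natural isomorphisms.

Passing to left adjoints, we obtain $T_X\iota_\sharp\cong\iota_\sharp\varphi_\sharp$ and $T_Kp_\sharp\cong p_\sharp\varphi_\sharp$.
We evaluate these on the family of objects $E_x$, $x\in\partial X_0$, and we obtain the last assertion.
\end{proof}

\section{Knot group}

Choose base points $x_0\in\partial X_0$ and $x_1=\varphi(x_0)$.
The map $\Psi_X$ and the homotopy in Proposition \ref{equivalence} give an isomorphism $\psi\colon\Z[G_0]^\times\to\Z[G_1]^\times$ of fundamental groups.

\begin{proposition}\label{group}
Suppose that condition $(1)$ or $(2)$ of Theorem \ref{main-theorem} holds.
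Then $\psi(G_0)=G_1$.
\end{proposition}

\begin{proof}
Join $x_i$ to $\infty$ by a path in $X_i$.
Since $T_X$ preserves the stalk at $\infty$, it restricts to an equivalence from $\Z[G_0]$-modules to $\Z[G_1]$-modules that preserves underlying abelian groups.
It is therefore given by a ring isomorphism $\psi_\infty\colon\Z[G_0]\to\Z[G_1]$.
This respects the augmentations, because $T_X\Z\cong\Z$.

Proposition \ref{equivalence} also identifies the stalk of $L$ at $x_0$ with the stalk of $T_XL$ at $x_1$.
The two identifications differ by a natural automorphism of the forgetful functor, that is, by a unit $w\in\Z[G_1]$.
Thus $\psi(r)=w\,\psi_\infty(r)\,w^{-1}$.
It suffices to prove that $\psi_\infty^{-1}(G_1)\subset\pm G_0$ and that $w\in\pm G_1$.
Indeed, the augmentation then gives $\psi_\infty^{-1}(G_1)\subset G_0$, and equality holds because both sets are bases of $\Z[G_0]$.
Under (1) both assertions are immediate.
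We assume (2).

{\it Step 1: duality.}
Let $D=R\mathcal{H}om(\,\cdot\,,\Z_{S^4})$.
Since $\varphi_t$ commutes with $\xi\mapsto-\xi$, the transpose of the kernel in (a) satisfies the microsupport condition for $\varphi_t^{-1}$.
By uniqueness, it is the kernel of $T^{-1}$.
Hence $R\Gamma(S^4;T\cE\otimes T\cF)\cong R\Gamma(S^4;\cE\otimes\cF)$ naturally.
By Verdier duality, $\Hom(\cE,D\cF)$ is the dual of $R\Gamma(S^4;\cE\otimes\cF)$, up to a fixed shift.
It follows that $DT\cong TD$.

For $\xi\in\Lambda_K$, let $\cC_\xi$ be the quotient of $\Sh$ by the sheaves $\cF$ with $\xi\notin\MS(\cF)$.
The functor $D$ descends to a contravariant functor $\cC_{-\xi}\to\cC_\xi$.
Put $P=\Z_K[-1]$, so that $DP\cong P$.
Given a morphism $u\colon\cF\to D\cF$, we pair $\alpha\in\Hom_{\cC_\xi}(P,\cF)$ with $\alpha'\in\Hom_{\cC_{-\xi}}(P,\cF)$ by
$$\langle\alpha,\alpha'\rangle_\xi=D\alpha'\circ u\circ\alpha\in\Hom_{\cC_\xi}(P,DP)\cong\Z.$$
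The same formula, with $P=\Z_{S^4}$ and the category of germs of sheaves at $\infty$, defines a pairing $\langle\ ,\ \rangle_\infty$.
The functor $T$ commutes with $D$, induces equivalences of these quotient categories, and preserves the objects $P$.
Therefore it carries the pairings of $u$ to the pairings of $Tu$, up to sign.

{\it Step 2: the pairing at $\infty$.}
For a $\Z[G_i]$-module $L$, a morphism $j_!L\to Dj_!L$ is the same as a $G_i$-invariant bilinear form on $L$, and $\langle\ ,\ \rangle_\infty$ is that form.
Take $L=\Z[G_0]$, and let $u$ be given by the form $\beta$ for which $G_0$ is an orthonormal basis.
By Step 1, $Tu$ is given by $\pm\beta$.
So $\beta$ is also invariant under $G_1$.
For $\gamma\in G_1$, the element $v=\psi_\infty^{-1}(\gamma)$ then satisfies $\beta(v,v)=\beta(1,1)=1$.
This forces $v\in\pm G_0$.

We now identify $G_0=G_1=G$ by $\psi_\infty$.
Let $\mu_0,\mu_1\in G$ be meridians at $x_0,x_1$ that correspond under $\varphi$.
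Then $w\mu_0=\mu_1w$.

{\it Step 3: the pairing at $\xi$.}
By (b) and (c), the groups $\Hom_{\cC_{\pm\xi}}(P,j_!L)$ are the stalks of $L$ at two opposite points of a meridian $\mu$.
We identify them along half of the meridian.
We claim that
\begin{equation}\label{variation}
\langle l,l'\rangle_\xi=\pm\beta(l,(1-\mu)\mu^kl')\quad\mbox{for some }k\in\Z.
\end{equation}
The computation takes place in a normal plane of $K$.
Let $\ell$ be the closed ray in the direction $\xi$, and let $U_\pm$ be the complement of $\pm\ell$.
The natural maps $\Z_{\{0\}}[-1]\leftarrow\Z_{\pm\ell}[-1]\to\Z_{U_\pm}$ are isomorphisms in $\cC_{\pm\xi}$.
Through them, $l$ and $l'$ are the morphisms $\Z_{U_\pm}\to j_!L$ given by sections of $L$ over $U_\pm$.
The composite $\Z_{U_+}\to D\Z_{U_-}$ is the locally constant function $\beta(l,l')$ on $U_+\cap U_-$.
Its class in $\Hom(P,DP)=H^2(\R^2,\R^2\setminus0)$ is its image under the Mayer--Vietoris boundary map.
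This is the difference of its values on the two half-planes, which proves (\ref{variation}).

Let $\xi$ correspond to $x_0$.
The functor $T$ acts on the group at $\xi$ by $w$.
It acts on the group at $-\xi$ by $w$ times a power of $\mu_0$, because $\iota^*T_X\cong\varphi_*\iota^*$ is an isomorphism of local systems and $\mu_0$ generates $\pi_1(\partial X_0)$.
By Step 1, (\ref{variation}) and $\mu_1w=w\mu_0$, there is an integer $k$ such that
$$\beta(wl,w(1-\mu_0)l')=\pm\beta(l,\mu_0^k(1-\mu_0)l')\quad\mbox{for all }l,l'\in\Z[G].$$
Hence $\overline{w}w(1-\mu_0)=\pm\mu_0^k(1-\mu_0)$, where the bar inverts group elements.
Since $\mu_0$ has infinite order, $1-\mu_0$ is not a zero divisor, and $\overline{w}w=\pm\mu_0^k$.
The coefficient of $1$ in $\overline{w}w$ is $\beta(w,w)>0$.
Therefore $\beta(w,w)=1$, and $w\in\pm G$.
\end{proof}

\section{Spin bordism}

In this section, $X$ is a connected CW complex with fundamental group $G$, whose universal cover $\widetilde{X}$ has $H_4(\widetilde{X})=0$.
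Both $S^2$ and the exterior of a 2-knot have this property.

\begin{proposition}\label{bordism}
Let $W$ be a compact connected spin 4-manifold with non-empty connected boundary, and let $b\colon\partial W\to X$ be a map.
Suppose that $h\circ b$ extends to a map $g\colon W\to Y(X)$, and that $\rho=g_*\colon\pi_1(W)\to\Z[G]^\times$ takes values in $G$.
Then $[W,b,\rho]=0$ in $Q(X)$.
\end{proposition}

We test the class against characters of $Q(X)$; compare \cite{brumfiel-morgan}.
The components of $\Omega X$ give a decomposition $A(X)=\bigoplus_{\gamma\in G}A^\gamma$ into subcomplexes, with $A^\gamma A^{\gamma'}\subset A^{\gamma\gamma'}$.
We write $z^\gamma$ for the component of $z$ in $A^\gamma$.
The identity component is $A^1=C_*(\Omega\widetilde{X})$, and $H_1(A^1)=\pi_2(X)$.

\begin{lemma}\label{character}
For every homomorphism $\chi\colon Q(X)\to\Q/\Z$, there are homomorphisms $q_1\colon H_1(A(X))\to\Z/2$ and $q_2\colon H_2(A(X))\to\Q/\Z$ with the following properties. \\
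$(1)$ They are invariant under left and right multiplication by $G$. \\
$(2)$ $q_2(vv')=\frac12q_1(v)q_1(v')$ for $v,v'\in H_1(A(X))$. \\
$(3)$ The Hurewicz map $\pi_3(X)\to H_2(A^1)$, followed by $q_2$, is $\chi\circ\sigma$.
\end{lemma}

\begin{proof}
Write $\pi_k$ for $\pi_k(X)$.
By (\ref{ahss}), the formula $\chi\sigma(v\circ\eta)=\frac12q_1(v)$ defines a $G$-invariant homomorphism $q_1\colon\pi_2\to\Z/2$.
Since $H_4(\widetilde{X})=0$, Whitehead's exact sequence and the Serre spectral sequence of the path fibration give exact sequences
\begin{gather*}
0\to\Gamma(\pi_2)\to\pi_3\to H_3(\widetilde{X})\to0,\\
0\to\pi_2\otimes\pi_2\to H_2(A^1)\to H_3(\widetilde{X})\to0.
\end{gather*}
Here $\Gamma(\pi_2)$ is generated by the elements $v\circ\eta$, and $\pi_2\otimes\pi_2$ is embedded by the Pontryagin product.
The Hurewicz map sends the first sequence to the second, and it is an isomorphism on $H_3(\widetilde{X})$.
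It sends $v\circ\eta$ to $\pm v\otimes v$, because $\eta$ has Hopf invariant one.
Thus $H_2(A^1)$ is the pushout of $\pi_3$ and $\pi_2\otimes\pi_2$ along $\Gamma(\pi_2)$.

The homomorphisms $\chi\sigma$ and $v\otimes v'\mapsto\frac12q_1(v)q_1(v')$ agree on $\Gamma(\pi_2)$.
So they define $q_2$ on $H_2(A^1)$, and $q_2$ is invariant under conjugation by $G$.
We extend $q_1$ and $q_2$ to the other components by $q_k(z\gamma)=q_k(z)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bordism}]
We first recall explicit models; see \cite{adams}, \cite[\S1.3.1]{lurie}, \cite{rivera-zeinalian}.
Let $\mathcal{G}$ be a simplicial group modeling $\Omega X$.
We take $X$ to be the homotopy coherent nerve of $\mathcal{G}$, and $A(X)$ to be the algebra of normalized chains on $\mathcal{G}$.
The covering space of $Y(X)$ with fundamental group $G$ is a Kan subcomplex of the differential graded nerve of $A(X)$.
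A map to it from an ordered simplicial complex is a twisting cochain $a$.
Such a cochain assigns to each simplex $\Delta=[0\cdots k]$, $k\geq1$, an element $a(\Delta)\in A(X)$ of degree $k-1$, so that edges are sent to representatives of elements of $G$, and
\begin{equation}\label{twisting}
\partial a(\Delta)=B_a(\Delta):=\sum_{j=1}^{k-1}(-1)^j\bigl(a[0\cdots\widehat{j}\cdots k]-a[0\cdots j]\,a[j\cdots k]\bigr).
\end{equation}
Changing $a(\Delta)$ by a boundary is a homotopy of $\Delta$ relative to $\partial\Delta$.
Let $\gamma(\Delta)\in G$ be the class of $a[0k]$.

For a map $f$ to $X$, the composite $h\circ f$ is the twisting cochain $a_f$ that assigns to $\Delta$ the fundamental chain of Adams' $(k-1)$-cube of paths in $\mathcal{G}$.
A cube is connected, so that $a_f(\Delta)\in A^{\gamma(\Delta)}$.
If $f$ is defined only on $\partial\Delta$, then $B_{a_f}(\Delta)$ is the fundamental cycle of the $(k-2)$-sphere in $\mathcal{G}$ adjoint to $f|_{\partial\Delta}$, up to translation by $\gamma(\Delta)$ and a sign depending only on $k$.

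Triangulate $W$ and order the vertices.
By the assumption on $\rho$, the map $g$ is represented by a twisting cochain $a$ that equals $a_b$ on $\partial W$.
All homotopies below are relative to $\partial W$.

{\it Step 1: extending $b$ over the 3-skeleton.}
Extend $b$ to a map $f$ on the edges, so that $a_f$ and $a$ give the same elements of $G$.
After a homotopy, $a=a_f$ on the edges.
The map $f$ extends over each triangle $\Delta$, and $c(\Delta)=a(\Delta)-a_f(\Delta)$ is a 1-cycle.
By changing the extension, we can change $a_f(\Delta)$ by any class in $H_1(A^{\gamma(\Delta)})\cong\pi_2(X)$.
After such a change and a homotopy of $a$, we have
\begin{equation}\label{off}
c(\Delta)^{\gamma(\Delta)}=0\quad\mbox{for every triangle }\Delta.
\end{equation}
For a 3-simplex $\Delta$, equation (\ref{twisting}) reads
\begin{equation}\label{cocycle}
\partial a(\Delta)=B_{a_f}(\Delta)+\bigl(a[01]\,c[123]-c[023]+c[013]-c[012]\,a[23]\bigr).
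\end{equation}
The first term lies in $A^{\gamma(\Delta)}$.
By (\ref{off}), the second term has no component in $A^{\gamma(\Delta)}$.
Hence each of the two terms is a boundary.
For the first term, this says that $f|_{\partial\Delta}$ is trivial in $\pi_2(X)$.
We extend $f$ over the 3-skeleton.
Then $e(\Delta)=a(\Delta)^{\gamma(\Delta)}-a_f(\Delta)$ is a 2-cycle for each 3-simplex $\Delta$.
Both $c$ and $e$ vanish on $\partial W$.

{\it Step 2: the 4-simplices.}
For a 4-simplex $\Delta$, we take the component of (\ref{twisting}) in $A^{\gamma(\Delta)}$.
By (\ref{off}), the products $a_f[012]\,c[234]$ and $c[012]\,a_f[234]$ do not contribute.
We find that
\begin{multline*}
B_{a_f}(\Delta)-\bigl(c[012]\,c[234]\bigr)^{\gamma(\Delta)}\\
+\bigl(a[01]\,e[1234]-e[0234]+e[0134]-e[0124]+e[0123]\,a[34]\bigr)
\end{multline*}
is a boundary.
Fix a character $\chi$, apply $q_2$ of Lemma \ref{character}, and evaluate on the fundamental cycle of $W$.
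The last term gives the coboundary of the relative cochain $q_2\circ e$, so it contributes zero.
By (\ref{sum}), the first term contributes $\pm\chi[W,b,\rho]$.
Therefore $\chi[W,b,\rho]=\frac12I$, where
$$I=\sum_\Delta\ \sum_{\gamma\gamma'=\gamma(\Delta)}q_1\bigl(c[012]^\gamma\bigr)\,q_1\bigl(c[234]^{\gamma'}\bigr)\in\Z/2.$$

{\it Step 3: $I=0$.}
For a triangle $\Delta$, put
$$\widehat{c}(\Delta)=\sum_{\gamma\in G}q_1\bigl(c(\Delta)^\gamma\bigr)\,\gamma\,\gamma(\Delta)^{-1}\in(\Z/2)[G].$$
The second term of (\ref{cocycle}) is a boundary.
This says that $\widehat{c}$ is a cocycle with local coefficients $(\Z/2)[G]$, where $\pi_1(W)$ acts by conjugation through $\rho$.
Let $\widehat{W}\to W$ be the covering space associated with this action on the set $G$.
Then $\widehat{c}$ is a compactly supported mod 2 cocycle on $(\widehat{W},\partial\widehat{W})$.
Inversion in $G$ defines an involution $\nu$ of $\widehat{W}$ over $W$.

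Let $\gamma_{02}$ be the class of $a[02]$.
The summand of $I$ for $\Delta$ is the coefficient of $1$ in $\widehat{c}[012]\cdot\gamma_{02}\,\widehat{c}[234]\,\gamma_{02}^{-1}$.
So $I$ is the value of $\widehat{c}\smile\nu^*\widehat{c}$ on the fundamental class of $\widehat{W}$.
Let $S$ be a closed surface in $\widehat{W}$ dual to $\widehat{c}$.
Then $I$ is the mod 2 intersection number $S\cdot\nu(S)$.

On the components of $\widehat{W}$ given by elements with $\gamma^2=1$, the involution $\nu$ is the identity.
These components are spin, so self-intersection numbers in them are even.
On the union of the other components, $\nu$ acts freely.
We put the image of $S$ in the quotient by $\nu$ in general position.
Then $S$ meets $\nu(S)$ transversely, in a finite set on which $\nu$ acts freely.
Thus $I=0$.

We have shown that $\chi[W,b,\rho]=0$ for every character $\chi$.
Hence $[W,b,\rho]=0$.
\end{proof}

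\section{Proof of Theorem \ref{main-theorem}}

The following proposition uses neither (1) nor (2).

\begin{proposition}\label{boundary}
The diffeomorphism $\varphi\colon\partial X_0\to\partial X_1$ preserves orientation, and it is isotopic to an isomorphism of circle bundles.
\end{proposition}

\begin{proof}
The projection $S^*\R^4=\R^4\times S^3\to S^3$ restricts on $\Lambda_K$ to the Gauss map of $\partial N_K$, followed by the antipodal map of $S^3$.
Its degree is the Euler characteristic of $N_K$, which is $2$.
The degree does not change during the isotopy, so $\varphi$ preserves orientation.

Suppose that $\varphi$ is not isotopic to a bundle isomorphism.
By Gluck's theorem, $\varphi$ is then isotopic to $\tau$ in suitable trivializations, and $p\circ\varphi\simeq b_R$.
The map $h\circ b_R\simeq\Psi_K\circ h\circ p$ extends over $S^2\times D^2$, because $p$ does.
Proposition \ref{bordism} with $X=S^2$ gives $[S^2\times D^2,b_R,1]=0$.
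This contradicts (\ref{rotation}).
\end{proof}

After an isotopy, $\varphi$ extends to an orientation-preserving diffeomorphism $(N_{K_0},K_0)\to(N_{K_1},K_1)$.
Since $S^2\times D^2$ has only one spin structure, $\varphi$ respects the spin structures induced from $S^4$.

We apply Proposition \ref{bordism} to $X=X_1$, $W=X_0$, $b=\iota\circ\varphi$ and $g\simeq\Psi_X\circ h$.
Its hypotheses hold by Propositions \ref{equivalence} and \ref{group}.
We obtain
\begin{equation}\label{vanishing}
[X_0,\iota\circ\varphi,\psi]=0\quad\mbox{in }Q(X_1).
\end{equation}
This class is the image of the class of the closed spin manifold $X_0\cup_\varphi-X_1$ in $\Omega_4^{\Spin}(BG_1)$.
So the latter class comes from $\Omega_4^{\Spin}(X_1)$.
Since $X_1$ is a homology circle, we have $\Omega_4^{\Spin}(X_1)=\Omega_4^{\Spin}(S^1)=\Z$, detected by the signature.
The signature of $X_0\cup_\varphi-X_1$ is zero, by additivity.
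Hence this manifold bounds over $BG_1\times B\Spin$.

Kreck's theorem \cite[Theorem 2]{kreck} states the following in this setting.
Suppose that two compact spin 4-manifolds have the same Euler characteristic, and that their union along a diffeomorphism $\varphi$ of the boundaries bounds over $BG\times B\Spin$, by a map inducing isomorphisms from both fundamental groups to $G$.
Then $\varphi$ extends to a diffeomorphism after connected sum of both manifolds with the same number of copies of $S^2\times S^2$.
Both exteriors have Euler characteristic zero, so the theorem applies.
We extend the resulting diffeomorphism over $N_{K_0}$, and we find that $K_0$ and $K_1$ are stably equivalent.
\hfill $\qed$

\section{Proof of Theorem \ref{fibered}}

Let $F$ be a compact connected oriented 3-manifold with $\partial F=S^2$ and torsion-free fundamental group $J$.
Let $\widehat{F}=F\cup D^3$.
By the Poincar\'e conjecture, $\widehat{F}$ is a connected sum of aspherical manifolds and copies of $S^1\times S^2$.
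For a diffeomorphism $\theta$ of $F$ fixing $\partial F$, let $X(\theta)$ be its mapping torus, with boundary $S^2\times S^1$.

The {\it twist} $t_S$ along an embedded sphere $S\subset F$ is given on a collar $S^2\times[0,2\pi]$ of $S$ by $(y,t)\mapsto(R_ty,t)$.
Let $\mathcal{T}$ be the subgroup of $\pi_0\operatorname{Diff}(F\ \mathrm{rel}\ \partial F)$ generated by the twists.
It is the kernel of the action on $J$ \cite[\S2]{hatcher-wahl}.
Put $V=(\pi_2(F)\otimes\Z/2)_J$.

\begin{proposition}\label{twists}
There is an isomorphism $\delta\colon\mathcal{T}\to V$ with $\delta(t_S)=[S]$.
If $t\in\mathcal{T}$ and $[X(\theta t),\iota,\id]=0$ in $Q(X(\theta))$, then $\theta t$ is conjugate to $\theta$ in $\pi_0\operatorname{Diff}(F\ \mathrm{rel}\ \partial F)$.
\end{proposition}

\begin{proof}
The loop $R_t$ generates $\pi_1(\Map(S^2,S^2),\id)=\Z/2$, and this group is a quotient of $\pi_3(S^2)$.
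So $t_S$ is homotopic, relative to $\partial F$, to a map that differs from the identity only on a ball, and there by $S\circ\eta$.
For $t=t_{S_1}\cdots t_{S_k}$, formula (\ref{sum}) therefore gives
\begin{equation}\label{torus}
[X(\theta t),\iota,\id]=\sigma(S_1\circ\eta)+\cdots+\sigma(S_k\circ\eta).
\end{equation}
The group $G=J\rtimes\Z$ of $X(\theta)$ has a 4-dimensional classifying space, and $H_4(X(\theta))=0$.
Thus $H_5(BG,X(\theta))=0$.
By (\ref{ahss}), the map $V/(\theta_*-1)V\to Q(X(\theta))$ is injective.

Take $\theta=\id$.
If $t$ is isotopic to the identity, then the left side of (\ref{torus}) vanishes, and so $[S_1]+\cdots+[S_k]=0$ in $V$.
Hence $\delta$ is a well-defined homomorphism.

Choose disjoint spheres in $F$: one cutting off each punctured aspherical summand, and one non-separating sphere for each $S^1\times S^2$.
Since $F$ is homotopy equivalent to the wedge of the punctured summands, these spheres form a basis of $\pi_2(F)$ over $\Z[J]$, and hence a basis of $V$.
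Their twists commute, and have order at most two.
To see that $\delta$ is bijective, it remains to show that they generate $\mathcal{T}$.

The product of the twists along all boundary spheres of a punctured 3-sphere is trivial, as one sees by rotating about an axis through the punctures.
So if surgery along a disk turns $S$ into $S'$ and $S''$, then $t_S=t_{S'}t_{S''}$.
By surgeries along innermost disks, we reduce to the case where $S$ misses the chosen spheres.
Then $S$ bounds a punctured 3-sphere together with parallel copies of some of them, and the relation applies again.

Finally, suppose that the class in (\ref{torus}) vanishes.
Then $\delta(t)\in(\theta_*-1)V$.
The isomorphism $\delta$ carries conjugation by $\theta$ to $\theta_*$.
So $t=\theta^{-1}s\theta s^{-1}$ for some $s\in\mathcal{T}$, and $\theta t=s\theta s^{-1}$.
\end{proof}

We now prove Theorem \ref{fibered}.
Write $X_i=X(\theta_i)$ with fiber $F_i$, so that the circles $\{y\}\times S^1\subset\partial X_i$ are the meridians.
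By Proposition \ref{boundary}, we may choose the directions of the base circles and the identifications $\partial F_i=S^2$ so that $\varphi$ is isotopic to the identity of $S^2\times S^1$.
The group $J_i=\pi_1(F_i)$ is the commutator subgroup of $G_i$.
The isomorphism $\psi$ preserves meridians, so it restricts to an isomorphism $J_0\to J_1$ that carries $\theta_{0*}$ to $\theta_{1*}$.

Let $M_i=X_i\cup(D^3\times S^1)$.
The image of the class in (\ref{vanishing}) in $H_4(BG_1,X_1)=H_4(G_1)$ is $\psi_*[M_0]-[M_1]$, which therefore vanishes.
The Wang homomorphism $H_4(G_i)\to H_3(J_i)$ sends $[M_i]$ to $[\widehat{F}_i]$.
Hence $\psi_*[\widehat{F}_0]=[\widehat{F}_1]$.

By Swarup's theorem \cite{swarup}, an isomorphism with this property is induced by an orientation-preserving homotopy equivalence $\widehat{F}_0\to\widehat{F}_1$.
Since the groups are torsion-free, this map is homotopic to a diffeomorphism, by \cite[Theorem 0.7]{kreck-lueck} and geometrization.
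Moving the ball $D^3$ by an isotopy, we obtain a diffeomorphism $F_0\to F_1$ that is the identity on the boundary and induces $\psi$.

We use it to identify the fibers.
Then $\theta_0=\theta_1t$ with $t\in\mathcal{T}$.
By (\ref{vanishing}) and Proposition \ref{twists}, $\theta_0$ is conjugate to $\theta_1$.
So the identity of $S^2\times S^1$ extends to a diffeomorphism $X_0\to X_1$, and then to an orientation-preserving diffeomorphism $(S^4,K_0)\to(S^4,K_1)$.
By the disk theorem, its restriction to a ball containing $K_0$ is isotopic to the inclusion.
Thus $K_0$ is isotopic to $K_1$, and a generic isotopy misses $\infty$.
\hfill $\qed$

\section{Examples}

Condition (1) holds for a fibered 2-knot whenever the group of the fiber is left-orderable.
So Theorem \ref{fibered} applies, for arbitrary Legendrian isotopies, to spins of fibered knots and to 2-knots whose closed fiber is the 3-torus.
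By \cite{brw}, it also applies to the $n$-twist spin of the torus knot $T(p,q)$ when $n,p,q\geq2$ are pairwise coprime and $\{n,p,q\}\neq\{2,3,5\}$.
For symmetric isotopies, it applies to every twist-spun knot whose closed fiber has no summand with non-trivial finite fundamental group.

Let $K$ be the $n$-twist spin of a non-trivial knot $k$, where $n\geq3$ is odd.
Let $X$ be its exterior and $G$ its group.
Let $\Sigma$ be the $n$-fold cyclic branched cover of $k$, and let $F$ be the complement in $\Sigma$ of an invariant open ball centered on the branch set.
Zeeman \cite{zeeman} showed that $X=F\times_{\Z/n}S^1$.
We regard $F$ as a fiber of $X$, and $\partial F$ as an element of $\pi_2(X)$.

\begin{proposition}\label{nonzero}
We have $\sigma(\partial F\circ\eta)\neq0$ in $Q(X)$.
\end{proposition}

\begin{proof}
Since $X$ is a homology circle, $(BG,X)$ has the homology and cohomology of $G$ in degrees at least 3.
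The class of $\partial F$ in $H_3(BG,X;\Z/2)$ corresponds to $[\Sigma]\in H_3(G;\Z/2)$.
By (\ref{ahss}), it suffices to find $x\in H^3(G;\Z/2)$ with
\begin{equation}\label{class}
x[\Sigma]=1,\qquad Sq^2x=0.
\end{equation}

We first find such a class on $J=\pi_1(\Sigma)$.
Let $P$ be the $n$-fold cyclic branched cover of a prime summand of $k$.
There is a map $\Sigma\to P$ of degree one, so it is enough to treat $P$.
The manifold $P$ is irreducible and not simply connected \cite{smith}, \cite{plotnick-spheres}.
If $\pi_1(P)$ is infinite, then $P$ is aspherical, and we take the generator of $H^3(P;\Z/2)$.

If $\pi_1(P)$ is finite, then its Sylow subgroups are cyclic or generalized quaternion.
If they were all cyclic, then $H_1(P)$ would be a non-trivial cyclic group.
But $H_1(P)$ is a direct double for odd $n$, by Plans' theorem; see \cite{gordon-plans}.
So a Sylow 2-subgroup $S$ is generalized quaternion.
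The group $H_3(\pi_1(P);\Z/2)=\Z/2$ is generated by $[P]$, and we take the dual class $x$.
In $H^*(S;\Z/2)$, every class of degree 3 is a polynomial in classes of degree 1, and every product of four classes of degree 1 vanishes.
So $Sq^2x$ restricts to zero on $S$, and hence $Sq^2x=0$.

Now replace the class on $J$ by the sum of its $n$ images under the deck transformations.
As $n$ is odd, (\ref{class}) still holds, and $H^*(J;\Z/2)^{\Z/n}=H^*(J\rtimes\Z/n;\Z/2)$.
We pull the class back to $G=J\rtimes\Z$.
\end{proof}

The last proof uses the odd order of the monodromy in the same way as \cite{gordon}, \cite{plotnick}, but on $Y(X)$ instead of $X$.

\vskip 6pt

\noindent
{\it Proof of Theorem \ref{gluck}}.
We identify the exteriors of $K$ and $K^*$ with $X$, and we write $Y=Y(X)$.
The circle acts on $X=F\times_{\Z/n}S^1$ through the second factor.
There are coordinates $\partial X=S^2\times S^1$ in which $\partial F=S^2\times\{0\}$ and the action is $(y,z)\mapsto(R_{mt}y,z+nt)$ for some integer $m$.
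Changing these coordinates by $\tau$ only changes $m$.
So, by Gluck's theorem, we may assume that the meridians of $K$ are the circles $\{y\}\times S^1$, and that those of $K^*$ are their images under $\tau$.

Let $\Pi$ be the abelian group $\pi_1(\Map(\partial X,\partial X),\id)$.
Let $r,s\in\Pi$ be the loops $(y,z)\mapsto(y,z+t)$ and $(y,z)\mapsto(R_ty,z)$.
Then $2s=0$, and the circle action gives the element $\alpha=nr+ms$.
Let $\Pi_0\subset\Pi$ be the subgroup of loops $\ell$ for which
$$h\iota\circ\ell=\lambda\circ h\iota\quad\mbox{in }\pi_1(\Map(\partial X,Y),h\iota)$$
for some $\lambda\in\pi_1(\Map(Y,Y),\id)$.
The circle acts on all of $X$, and $h$ is natural, so that $\alpha\in\Pi_0$.

Suppose that $\Lambda_K$ is Legendrian isotopic to $\Lambda_{K^*}$.
Proposition \ref{equivalence} gives a diffeomorphism $\varphi$ of $\partial X$ and a self-equivalence $\Psi_X$ of $Y$ with $\Psi_X\,h\iota\,\varphi^{-1}\simeq h\iota$.
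If $\ell$ and $\lambda$ are related as above, then so are $\varphi\ell\varphi^{-1}$ and $\Psi_X\lambda\Psi_X^{-1}$.
Hence $\varphi\alpha\varphi^{-1}\in\Pi_0$.

By Proposition \ref{boundary}, $\varphi$ is isotopic to a product of reflections followed by $\tau$.
Conjugation by $\varphi$ therefore sends $r$ to $\pm r+s$, and fixes $s$.
Since $n$ is odd, $\varphi\alpha\varphi^{-1}=\pm\alpha+s$.
It follows that $s\in\Pi_0$.

Let $\lambda$ be a loop corresponding to $s$.
We restrict $\lambda\circ h$ to $F$, and apply the homotopy extension property.
We obtain a map $g\colon F\times S^1\to Y$ that equals $h$ on $F\times\{0\}$, and equals $h\circ b_R$ on $\partial F\times S^1$.
Here $b_R$ takes values in $\partial F\subset X$.
With a pole as base point, $\rho=g_*$ is the inclusion on $\pi_1(F)$ and is trivial on $\pi_1(S^1)$.
In particular, it takes values in $G$.
Give $S^1$ the bounding spin structure.
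Proposition \ref{bordism} shows that $[F\times S^1,b_R,\rho]=0$.

On the other hand, $(F\times S^1)\cup(\partial F\times D^2)$ bounds $F\times D^2$ over $BG$.
So, by (\ref{rotation}),
$$[F\times S^1,b_R,\rho]=\pm[\partial F\times D^2,b_R,1]=\sigma(\partial F\circ\eta).$$
This contradicts Proposition \ref{nonzero}.
\hfill $\qed$

\begin{thebibliography}{99}

\bibitem{adams} J. F. Adams, {\it On the cobar construction}, Proc. Nat. Acad. Sci. U.S.A. 42 (1956).

\bibitem{asplund} J. Asplund, {\it Fiber Floer cohomology and conormal stops}, J. Symplectic Geom. 19 (2021).

\bibitem{brw} S. Boyer, D. Rolfsen, B. Wiest, {\it Orderable 3-manifold groups}, Ann. Inst. Fourier 55 (2005).

\bibitem{brumfiel-morgan} G. Brumfiel, J. Morgan, {\it The Pontrjagin dual of 4-dimensional spin bordism}, arXiv:1803.08147.

\bibitem{cappell-shaneson} S. Cappell, J. Shaneson, {\it There exist inequivalent knots with the same complement}, Ann. of Math. 103 (1976).

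\bibitem{celn} K. Cieliebak, T. Ekholm, J. Latschev, L. Ng, {\it Knot contact homology, string topology, and the cord algebra}, J. \'Ec. polytech. Math. 4 (2017).

\bibitem{kch} T. Ekholm, J. Etnyre, L. Ng, M. Sullivan, {\it Knot contact homology}, Geom. Topol. 17 (2013).

\bibitem{ens} T. Ekholm, L. Ng, V. Shende, {\it A complete knot invariant from contact homology}, Invent. Math. 211 (2018).

\bibitem{gluck} H. Gluck, {\it The embedding of two-spheres in the four-sphere}, Trans. Amer. Math. Soc. 104 (1962).

\bibitem{gordon-plans} C. McA. Gordon, {\it A short proof of a theorem of Plans on the homology of the branched cyclic coverings of a knot}, Bull. Amer. Math. Soc. 77 (1971).

\bibitem{gordon} C. McA. Gordon, {\it Knots in the 4-sphere}, Comment. Math. Helv. 51 (1976).

\bibitem{gks} S. Guillermou, M. Kashiwara, P. Schapira, {\it Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

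\bibitem{hatcher-wahl} A. Hatcher, N. Wahl, {\it Stabilization for mapping class groups of 3-manifolds}, Duke Math. J. 155 (2010).

\bibitem{ks} M. Kashiwara, P. Schapira, {\it Sheaves on manifolds}, Springer, 1990.

\bibitem{kreck} M. Kreck, {\it Surgery and duality}, Ann. of Math. 149 (1999).

\bibitem{kreck-lueck} M. Kreck, W. L\"uck, {\it Topological rigidity for non-aspherical manifolds}, Pure Appl. Math. Q. 5 (2009).

\bibitem{kuo-li} C. Kuo, W. Li, {\it Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

\bibitem{lurie} J. Lurie, {\it Higher algebra}, 2017.

\bibitem{matsuda} H. Matsuda, {\it 2-knot homology and Roseman move}, arXiv:1909.07024.

\bibitem{smith} J. Morgan, H. Bass (eds.), {\it The Smith conjecture}, Academic Press, 1984.

\bibitem{nadler-shende} D. Nadler, V. Shende, {\it Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

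\bibitem{ng2} L. Ng, {\it Knot and braid invariants from contact homology II}, with an appendix written jointly with S. Gadgil, Geom. Topol. 9 (2005).

\bibitem{ng-frame} L. Ng, {\it Framed knot contact homology}, Duke Math. J. 141 (2008).

\bibitem{okamoto} Y. Okamoto, {\it Legendrian non-isotopic unit conormal bundles in high dimensions}, arXiv:2410.15936.

\bibitem{plotnick-spheres} S. Plotnick, {\it Finite group actions and nonseparating 2-spheres}, Proc. Amer. Math. Soc. 90 (1984).

\bibitem{plotnick} S. Plotnick, {\it Equivariant intersection forms, knots in $S^4$, and rotations in 2-spheres}, Trans. Amer. Math. Soc. 296 (1986).

\bibitem{rivera-zeinalian} M. Rivera, M. Zeinalian, {\it Cubical rigidification, the cobar construction and the based loop space}, Algebr. Geom. Topol. 18 (2018).

\bibitem{shende} V. Shende, {\it The conormal torus is a complete knot invariant}, Forum Math. Pi 7 (2019).

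\bibitem{swarup} G. A. Swarup, {\it On a theorem of C. B. Thomas}, J. London Math. Soc. 8 (1974).

\bibitem{teichner} P. Teichner, {\it On the signature of four-manifolds with universal covering spin}, Math. Ann. 295 (1993).

\bibitem{zeeman} E. C. Zeeman, {\it Twisting spun knots}, Trans. Amer. Math. Soc. 115 (1965).

\end{thebibliography}

\end{document}
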